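\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ex}{\operatorname{exit}}
\newcommand{\en}{\operatorname{entry}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\begin{document}

\title{The sofic shifts conjugate to renewal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37B10; Secondary 68Q45.}
\keywords{sofic shift, renewal system, cross section, flow equivalence, decidability}

\begin{abstract}
A renewal system is the subshift of all concatenations of words from a finite list. S.~Williams showed in 1990 that an irreducible sofic shift need not be topologically conjugate to a renewal system. We determine exactly when it is, and obtain the following. An irreducible sofic shift is conjugate to a renewal system if and only if it has a cover with a discrete cross section on which the state can be read from nearby labels. This condition reduces to one on finitely many periodic points, and it is decidable. For an almost finite type shift with mixing Fischer cover, it says that no periodic orbit has more preimage orbits than it has points. Every irreducible sofic shift is flow equivalent to a renewal system.
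\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In what follows, $X$ is an irreducible sofic shift and $\sigma$ is the shift map. For a finite set $\mathcal W$ of nonempty words, the \emph{renewal system} $X(\mathcal W)$ consists of the bi-infinite concatenations of words in $\mathcal W$. Every renewal system is irreducible and sofic. Being a renewal system is a property of a presentation, and it can be lost under recoding. We study the problem of deciding which $X$ are topologically conjugate to renewal systems.

The problem goes back to Adler, who asked whether all irreducible shifts of finite type (SFTs) are. Goldberger, Lind and Smorodinsky \cite{GLS} showed that renewal systems realize all SFT entropies; see also Hong and Shin \cite{HS}. Restivo \cite{R} showed that one can decide whether a given sofic shift is \emph{equal} to a renewal system. Williams \cite{W} found an irreducible sofic shift conjugate to none. Johansen \cite{J} asked the flow equivalence version of Adler's question and realized many values of the Bowen--Franks invariant. We know of no earlier characterization of the sofic shifts conjugate, or flow equivalent, to renewal systems.

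We solve both problems for all irreducible sofic shifts. Theorem \ref{main} says that $X$ is conjugate to a renewal system exactly when one can guess the state of a cover by a local rule, in such a way that every point has a lift for which the guess is right with bounded gaps. Theorem \ref{decide} shows that this is decidable. Theorem \ref{flow} shows that the obstruction always disappears after a time change. For an SFT the criterion holds trivially, so the questions of Adler and Johansen are answered in passing. Our subject is the strictly sofic case, where the criterion can fail and where most of the work lies.

The method shares its use of return words with that of Boyle and Chuysurichay \cite[Secs.~5, 6 and Appendix A]{BC}. Using the flow codes of \cite{BCE}, they build flow equivalences by fixing a discrete cross section and rewriting its return words. We rewrite return words without changing lengths, so that the result is a conjugacy. The new presentation allows the past of one point to be joined to the future of another, and each illegal junction is paid for by a rare string of return words in $X$. In a sofic shift, that string can also follow pasts for which it was not designed, and no local rule can exclude them. This forces junctions to accumulate. The main new ingredient is a finite family of clusters of junctions, called zones, which is closed under the forced operations.

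Section \ref{sec:def} contains background, and Section \ref{sec:crit} states the criterion. We construct zones in Section \ref{sec:zones} and the conjugacy in Section \ref{sec:code}. In Section \ref{sec:cuts} we show that the image is a renewal system. Section \ref{sec:per} treats decidability, and Section \ref{sec:flow} treats flow equivalence and almost finite type shifts. A preliminary recoding is deferred to Appendix \ref{app}.

\section{Definitions and background}\label{sec:def}

We refer to \cite{LM} for standard facts of symbolic dynamics.

\subsection{Presentations}
Graphs are finite and directed, and $X_G$ is the edge shift of $G$. A path $x$ is \emph{at} the vertex $g$ at time $i$ if the edge $x_i$ starts at $g$. A labeled graph \emph{presents} $X$ if $X$ is the set of labels of its bi-infinite paths. A \emph{lift} of a word or point is a path with that label. The \emph{relation} of a word is the set of pairs (initial vertex, terminal vertex) of its lifts.

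Let $F$ be the right Fischer cover of $X$. It is an irreducible right resolving presentation. It has a \emph{magic} word, that is, a word all of whose lifts end at one vertex. Let $p$ be the period of $F$, and let $\kappa\colon V(F)\to\Z/p$ increase by one along each edge.

\subsection{The subset graph}
The vertices of the labeled graph $\Gamma$ are the nonempty sets $S\subset V(F)$ for which some word can be read from every vertex of $S$ and leads all of them to one vertex. There is an edge labeled $a$ from $S$ to $S'$ when every vertex of $S$ has an edge labeled $a$ into $S'$. This is a variant of the universal automaton \cite{LS}.

The singletons form a copy of $F$. Every vertex of $\Gamma$ leads to a singleton and can be reached from one. A path in $\Gamma$ yields a path in $F$ with the same label, and $\kappa$ is constant on each $S$. So $\Gamma$ is an irreducible presentation of $X$ of period $p$.

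\subsection{Cross sections}
A \emph{discrete cross section} of a subshift is a clopen set which meets every orbit. We will use Krieger's marker lemma \cite[Lemma 10.1.8]{LM}: for $N\ge1$ there is a clopen $C\subset X$ such that $C,\sigma C,\dots,\sigma^{N-1}C$ are disjoint, and $x[-N,N]$ has a period less than $N$ whenever $\sigma^ix\notin C$ for $|i|<N$.

\begin{lemma}\label{splicing}
Let $Z$ be an SFT. Suppose that certain times in each point are called cuts, that this notion commutes with the shift, and that every interval of length $N$ contains a cut. Suppose also that $z(-\infty,0)z'[0,\infty)\in Z$ whenever $0$ is a cut of both $z$ and $z'$. Then $Z$ is a renewal system.
\end{lemma}
\begin{proof}
Let $Z$ be $M$-step. Let $\mathcal W$ consist of the words $z[i,j)$ with $i,j$ cuts of $z$ and $M\le j-i\le M+N$. Then $Z\subset X(\mathcal W)$. The product of any two words of $\mathcal W$ occurs in $Z$, and every word of length $M+1$ in $X(\mathcal W)$ lies in such a product. So $X(\mathcal W)\subset Z$.
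\end{proof}

\section{The criterion}\label{sec:crit}

\begin{definition}
A \emph{selector} for an irreducible presentation of $X$ is a locally constant map $q$ from $X$ into one cyclic class of vertices, with the following property. For some $K_0$, every $x\in X$ has a lift which is at $q(\sigma^ix)$ at time $i$ for at least one $i$ in each interval of $K_0$ integers.
\end{definition}

These lifts form an SFT covering $X$. Those which agree with $q$ at time $0$ form a discrete cross section of that SFT, on which the vertex is determined by nearby labels.

\begin{theorem}\label{main}
For an irreducible sofic shift $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is topologically conjugate to a renewal system.
\item Some irreducible presentation of $X$ has a selector.
\item $\Gamma$ has a selector.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof that $(1)\Rightarrow(2)\Rightarrow(3)$]
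Let $\Phi\colon X(\mathcal W)\to X$ be a conjugacy of radius $n$. Present $X(\mathcal W)$ by a bouquet of loops at a vertex $b$. Form the graph whose vertices are the pairs (vertex at time $0$, $y[-n,n)$) and whose edges are the pairs (edge at time $0$, $y[-n,n]$), taken over all paths in the bouquet, with $y$ the label of the path. Label such an edge by $\Phi(y)_0$. This is an irreducible presentation of $X$, and its vertices over $b$ lie in one cyclic class. Put $q(x)=(b,(\Phi^{-1}x)[-n,n))$ if this is a vertex. Otherwise let $q(x)$ be a fixed vertex of that class. Then $q$ is a selector.

Now let $G$ be any irreducible presentation. For $g\in V(G)$, consider the words which contain a magic word and have a lift in $G$ ending at $g$. Let $S(g)$ be the set of their terminal vertices in $F$. If $G$ has an edge labeled $a$ from $g$ to $g'$, then every vertex of $S(g)$ has an edge labeled $a$ into $S(g')$. Following a path from $g$ whose label contains a magic word, we see that $S(g)\in V(\Gamma)$. Thus $S$ induces a label preserving homomorphism $G\to\Gamma$. It maps cyclic classes into cyclic classes, and so maps selectors to selectors.
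\end{proof}

The proof that $(3)\Rightarrow(1)$ occupies Sections \ref{sec:zones}--\ref{sec:cuts}. It starts from the next proposition, proved in Appendix \ref{app}.

\begin{proposition}\label{normal}
Suppose $\Gamma$ has a selector. Then either $X$ is conjugate to a renewal system, or after recoding $X=\pi(X_G)\subset X_H$, where $\pi\colon G\to H$ is a graph homomorphism, $G$ is irreducible, and there are $Q\subset V(G)$ and distinct vertices $v\in Q$ and $v_0$ such that:
\begin{enumerate}
\item[(G1)] $Q$ meets every cycle, and $\pi$ is injective on $Q$.
\item[(G2)] Some $\kappa\colon V(G)\to\Z/p$ increases by one along edges and vanishes on $Q$. There are loops at $v$ of all large lengths divisible by $p$.
\item[(G3)] Each of $v,v_0$ is alone in its $\pi$-fiber.
\item[(G4)] The strong component of $v_0$ in $G-v$ contains $Q\setminus\{v\}$. It also contains two loops at $v_0$ with distinct labels of equal length.
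\end{enumerate}
\end{proposition}

\section{Zones}\label{sec:zones}

Fix the data of Proposition \ref{normal}. Put $o=\pi(v)$ and $U=\pi(Q)$, and let $\hat u$ be the vertex of $Q$ over $u\in U$. We call $o$ \emph{outer} and the other vertices of $U$ \emph{inner}. Fix $K$ such that any path is in $Q$ at least once in any $K$ consecutive times.

A path \emph{avoids} $v$ if none of its vertices, endpoints included, is $v$. Words avoiding $o$ are defined likewise. An \emph{excursion} is a first return word of $X$ from $o$ to $o$, or a lift of one. By (G3), excursions can be concatenated freely. The infinite part of a point before its first visit to $o$, or after its last, is called an infinite excursion.

\subsection{Exit and entry words}
An \emph{index} is one of $1$, $2$, $(3,j)$, where $0\le j<K$. For an inner $u$ and an index $\iota$, let $\ex(u,\iota)$ be the label of a path made of three parts:
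\begin{itemize}
\item a path from $\hat u$ to $v_0$ avoiding $v$, depending only on $u$;
\item a loop at $v_0$ avoiding $v$;
\item a fixed shortest path from $v_0$ to $v$.
\end{itemize}
By (G4), we can give the loops a common length, and distinct labels for distinct $(u,\iota)$. Then any word ends with at most one exit word. Let $E(u)$ be the set of initial vertices of lifts of $\ex(u,\iota)$. It contains $\hat u$, and by (G3) it does not depend on $\iota$. Symmetrically, we choose words $\en(u,\iota)$ from $o$ to $u$, and let $S(u)$ be the set of terminal vertices of their lifts. The function $\kappa$ vanishes on $E(u)$ and $S(u)$. Let $g_0$ bound the lengths of the exit and entry words.

\subsection{Pieces and zones}
Let $T\ge20K^2$ be a large integer, to be fixed in Section \ref{sec:code}, and put $B=1000T+K$. Define sets of $K$ consecutive integers by
\[
\begin{array}{lll}
I_1=T+[0,K), & I_2=100T+[0,K), & I_{(3,j)}=K^2+jK+[0,K),\\
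J_1=10T+[0,K), & J_2=1000T+[0,K), & J_{(3,j)}=2K^2+jK+[0,K).
\end{array}
\]
A \emph{piece} is a path avoiding $v$ whose length is divisible by $p$ and lies in one of these sets. Its \emph{type} is $A_1,A_2,A_3$ for the sets in the first row, and $B_1,B_2,B_3$ for those in the second.

A \emph{break} in a sequence of edges is a position at which the adjacent labels do not meet at a common vertex of $H$. We consider triples $(u,w,u')$, with $u,u'\in U$ and $w$ a sequence of pieces. The left end of $w$ counts as a break if $w$ does not start over $u$, and similarly on the right. If $w$ is empty, its only position is a break when $u\ne u'$.

The \emph{left index} of $w$ is $2$ if its first piece has type $A_1$. It is $(3,j)$ if its first piece has length $100T+j\in I_2$. In all other cases it is $1$. The \emph{right index} is defined in the same way from the last piece, using $B_1$ and $1000T+j\in J_2$.

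A \emph{left password} is a pair of pieces $a_3a_2$, separated by a break, with $|a_2|=100T+j\in I_2$ and $|a_3|\in I_{(3,j)}$. A \emph{right password} is a pair $b_2b_3$, separated by a break, with $|b_2|=1000T+j\in J_2$ and $|b_3|\in J_{(3,j)}$.

A \emph{seed} is a triple of one of three kinds:
\begin{itemize}
\item $(u,\emptyset,u')$ with $u\neq u'$, called \emph{basic};
\item $(u,a_3a_2,u')$, a left password with a break at its left end;
\item $(u,b_2b_3,u')$, a right password with a break at its right end.
\end{itemize}

Let $z=(u,w,u')$ have $u$ inner and left index $\iota$. A \emph{head} for $z$ is a piece $a$ from $Q$ to $E(u)$ with $|a|\in I_\iota$. A \emph{left extension} of $z$ is a triple $(u_1,aw,u')$, where $a$ is a head and the left end is a break. Symmetrically, a \emph{tail} runs from $S(u')$ to $Q$, has length in $J_\iota$ for the right index $\iota$, and gives \emph{right extensions}. Successive heads added to a seed have types $A_1,A_2,A_3$. Adding a tail does not change the left index, and adding a head does not change the right index. So left and right extensions commute.

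\begin{definition}
A \emph{plain zone} is obtained from a seed by at most two left extensions and at most two right extensions.

A \emph{right stub} is either a pair $(aw,u')$, where $a$ is a head for a plain zone $(u,w,u')$, or a pair $(b_2b_3,u')$ coming from a seed of the third kind. \emph{Left stubs} $(u,w)$ are defined symmetrically, with tails and left passwords.

A \emph{zone} is a plain zone, or a \emph{product} $(u,ww',u')$ of a left stub $(u,w)$ and a right stub $(w',u')$.
\end{definition}

A zone has at most $14$ pieces and at least one break. Unless it is basic, it has a piece of length at least $T$.

\begin{lemma}\label{closure}
\begin{enumerate}
\item Let $(w,u')$ be a right stub and $u\in U$. Then either $(u,w,u')$ is a zone, or $w=aw_0$, where $a$ starts at $\hat u$ and is a head for a plain zone $(u_0,w_0,u')$. The symmetric statement holds for left stubs.
\item If a plain zone $(u,w,u')$ is not basic, then $(u,w)$ is a left stub or $(w,u')$ is a right stub.
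\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $w$ is a right password, then $(u,w,u')$ is a seed. Otherwise $w=aw_0$ with $a$ a head. If $a$ does not start at $\hat u$, the left end is a break by (G1), so $(u,w,u')$ is a left extension of a plain zone. It is plain unless $a$ is a third head. In that case $w=a_3a_2a_1w_1$, and $(u,w,u')$ is the product of the left stub $(u,a_3a_2)$ and the right stub $(a_1w_1,u')$.

(2) The zone has a head, or has a tail, or is a password seed.
\end{proof}

A \emph{gap} is the part of a zone between two consecutive breaks.

\begin{lemma}\label{read}
The positions of the breaks of a zone determine the positions of its two ends, and its two indices.
\end{lemma}
\begin{proof}
We treat the left end; the right end is symmetric. By construction, the left end is a break unless $w$ begins with a right password, and that password is then followed by a break. A gap has length in $[2K^2,3K^2)$ only if it is a single piece of type $B_3$. Such a piece is always the second member of a right password. Hence the left end fails to be a break exactly when the first gap has length in some $J_{(3,j)}$. In that case the left end lies $1000T+j$ places before the first break, and the left index is $1$.

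Suppose the left end is a break. A first piece of type $A_1$ is followed by a break, or by a piece of type $B_2$ and then a break. A first piece of type $A_2$, $A_3$ or $B_2$ is followed by a break. In the only remaining case with a gap, the first gap contains a piece of type $B_1$. A gap has at most four pieces, so the decimal digits of $\lfloor \text{length}/T\rfloor$ count its pieces of types $A_1,B_1,A_2,B_2$. The length of the first gap therefore shows whether the first piece has type $A_1$ or $A_2$, and in the latter case gives its length.
\end{proof}

\section{Rewriting return words}\label{sec:code}

\subsection{Constants}
The points of $X$ avoiding $o$ form a proper subshift, which has smaller entropy \cite[Cor.~4.4.9]{LM}. A word avoiding $o$ becomes a word of that subshift after deleting $|V(G)|$ symbols at each end. So there are $1\le\alpha<\beta<e^{h(X)}$ such that $O(\alpha^n)$ words of length $n$ avoid $o$.

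The words from $o$ to $o$ have growth rate $h(X)$. Concatenate such words of one large length, and pad using (G2). This gives a finite set $\mathcal D$ of excursions having at least $\beta^n$ concatenations of length $n$, for all large $n\in p\Z$. By (G4) there are infinitely many excursions. Choose five distinct ones, $\mu_1,\dots,\mu_5$, outside $\mathcal D$. Let $k$ exceed their lengths and the lengths in $\mathcal D$. An excursion is \emph{short} if its length is less than $k$, and \emph{long} otherwise.

Consider the set of relations of the words of length $n$ which avoid $o$. It determines the corresponding set for $n+1$, so it is eventually periodic in $n$. Thus there are $n_1$ and arbitrarily large $D\in p\Z$ such that every word of length $n_1+D$ avoiding $o$ has the same relation as one of length $n_1$. Put $m_0=n_1+B$ and $m=m_0+D$.

If $l$ has length $m$ and avoids $o$, let $l^\circ$ be the word of length $m_0$ obtained by shortening its first $n_1+D$ symbols in this way. The last $B$ symbols are kept. Define $r^\circ$ symmetrically, keeping the first $B$ symbols. Finally put
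\[
n_0=2m_0+g_0+k+14B .
\]

\subsection{Cores}
A \emph{defect} $\delta$ consists of the label of a zone $(u,w,u')$ and two words $l,r$. If $u$ is inner, $l$ is a word of length $m$ avoiding $o$ and ending at $u$. If $u=o$, then $l$ is a short excursion or is empty. The word $r$ is described symmetrically. By Lemma \ref{read}, $\delta$ determines the indices $\iota,\iota'$ of the zone.

We assign distinct words $d(\delta)\in\mathcal D^*$ to the defects, and put
\[
c(\delta)=\mu_1\mu_2\mu_3\,d(\delta)\,\mu_4\mu_5,\qquad
s(\delta)=l^\circ\ex(u,\iota)\;c(\delta)\;\en(u',\iota')\,r^\circ .
\]
In $s(\delta)$ the factors on the side of an outer vertex are omitted. We require $|s(\delta)|=|l|+|w|+|r|$. This prescribes the length $n\in p\Z$ of $d(\delta)$.

To see that the assignment is possible, we count. For defects with $u=u'=o$ we have $n\geq T-C$, and at most $C\alpha^n$ of them require length $n$. Here $C$ is independent of $T$, because the number of pieces and the number of possible lengths of a piece are bounded. For the other defects $n\ge D-C_T$, and at most $C_T\alpha^n$ of them require length $n$, with $C_T$ independent of $D$. Since $\alpha<\beta$, we can choose first $T$ and then $D$ so that there are enough words.

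We call $c(\delta)$ a \emph{core}. Each $\mu_i$ occurs in it just once, so distinct occurrences of cores do not overlap.

Consider a lift of a finite excursion. If its label begins with $\en(u,\iota)$, its \emph{left anchors} are the times $s$ at which it is in $Q$ and
\[
s-|\en(u,\iota)|\in\{0\}\cup J_\iota .
\]
If its label begins with no entry word, its only left anchor is $0$. \emph{Right anchors} are defined symmetrically, with exit words and $I_\iota$.

An excursion is \emph{valid} if it is infinite, or if some lift has a left anchor $s$ and a right anchor $t$ with $t-s\ge n_0$. Valid excursions are long. Every lift of a sufficiently long excursion has anchors within $g_0+B$ of its ends. So all excursions of length at least $n_0+2g_0+2B$ are valid.

An occurrence of $c(\delta)$ in a point \emph{fits on the left} in each of these cases:
\begin{itemize}
\item $u$ is inner, and the preceding excursion is valid and ends with $l^\circ\ex(u,\iota)$;
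\item $l$ is empty, and the preceding excursion is long;
\item $l$ is a short excursion.
\end{itemize}
We use the same term for an occurrence of an initial part of $c(\delta)$. Fitting on the right is symmetric. An occurrence of a core is \emph{active} if it fits on both sides. Activity is decided by a window of bounded size.

\subsection{Diagrams}
Consider a bi-infinite sequence $y$ of edges of $G$, divided alternately into zones and nonempty paths. The paths, which may be infinite, are called \emph{segments}. Cutting the segments at their visits to $v$ divides them into \emph{stretches}. An end of a stretch is \emph{inner} if it adjoins a zone at an inner vertex of that zone. A short excursion adjoining a zone at an outer vertex is \emph{absorbed} by the zone. We impose two conditions.

\begin{enumerate}
\item[(D1)] The segment before a zone $(u,w,u')$ ends in $E(u)$ if $u$ is inner, and at $v$ otherwise. The segment after it starts in $S(u')$ or at $v$, correspondingly. No excursion is absorbed by two zones.
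\item[(D2)] Suppose a finite stretch has $e\ge1$ inner ends. Complete it to an excursion by attaching at each inner end a lift of the entry or exit word given by the zone's vertex and index. Then the completed path has a left anchor $s$ and a right anchor $t$ with $t-s\ge n_0+eD$.
\end{enumerate}

Each zone then defines a defect. At an inner vertex, $l$ or $r$ consists of the adjacent $m$ labels. At an outer vertex it is the absorbed excursion, or is empty if there is none. By (D1) and (D2), the intervals occupied by the words $lwr$ are disjoint.

Let $\psi(y)$ be obtained from the label $\pi(y)$ by replacing each $lwr$ with $s(\delta)$. Shortening preserves relations, so $\psi(y)$ has a lift and lies in $X$. Shortening occurs between the two anchors of (D2), and reduces their distance by $eD$. So the inserted cores are active. We call $y$ a \emph{diagram} if also:

\begin{enumerate}
\item[(D3)] The inserted cores are the only active cores of $\psi(y)$.
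\end{enumerate}

Let $Z$ be the set of edge sequences underlying diagrams.

\begin{proposition}\label{conj}
$Z$ is an SFT, and $\pi(Z)$ is conjugate to $X$.
\end{proposition}
\begin{proof}
First we show that $\pi(y)$ determines the zones, locally. Every break belongs to a zone. The word between consecutive breaks of one zone avoids $o$ and has length less than $n_0$. The word between consecutive breaks of different zones contains a segment, so it visits $o$ or has length at least $n_0$. Thus we can group the breaks into zones, and Lemma \ref{read} gives the ends and indices. It follows that $\psi(y)$ depends only on $\pi(y)$.

Conditions (D1)--(D3) concern windows of bounded size, since (D2) is automatic for very long stretches. So the diagrams, with their zones marked, form an SFT. Forgetting the marks is injective, so $Z$ is an SFT.

For $x\in X$, let $\phi(x)$ be obtained by replacing $s(\delta)$ with $lwr$ at each active core $c(\delta)$. The replaced intervals are disjoint, because a valid excursion has at least $n_0\geq 2m_0$ symbols between its entry and exit words. So $\phi$ is a block code. By (D3), $\phi(\psi(y))=\pi(y)$ for each diagram $y$.

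It remains to write a given $x$ as $\psi(y)$. For each finite excursion of $x$ whose validity is required by an active core, choose a lift witnessing validity. Lift the rest of $x$ arbitrarily. At each active core, remove the exit and entry words. Replace the lifts of $l^\circ$ and $r^\circ$ by lifts of $l$ and $r$ with the same endpoints, keeping the $B$ edges next to the zone. Replace the core by a zone with the prescribed label, together with lifts of any absorbed excursions. The result satisfies (D1) and (D2), its image under $\psi$ is $x$, and it satisfies (D3) by construction. Hence $\phi\colon X\to\pi(Z)$ is bijective.
\end{proof}

\section{Cuts}\label{sec:cuts}

We will apply Lemma \ref{splicing} to $Z$. A time $i$ in a diagram $y$ has a \emph{good past} in each of the following cases. In (L1) and (L2), the edge $y_{i-1}$ is required to lie in a segment.

\begin{enumerate}
\item[(L1)] The edge $y_{i-1}$ ends in $Q\setminus\{v\}$. The stretch containing it is left infinite, or its completion has a left anchor $s$ with $i-s\ge n_0+(e+1)D$. Here $e=1$ if the left end of the stretch is inner, and $e=0$ otherwise. Moreover, if the stretch is a finite excursion, it is valid.
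\item[(L2)] The edge $y_{i-1}$ ends at $v$, and its stretch is not absorbed by the preceding zone. Let $x^-$ be obtained from $\pi(y)(-\infty,i)$ by making the replacements for the zones preceding that segment. Then $x^-$ does not end with an initial part of a core which has at least three excursions and fits on the left.
\item[(L3)] For some left stub $(u,w)$, the sequence $y(-\infty,i)$ ends with $w$. The left end of $w$ is the left end of a zone of $y$ with left vertex $u$ and the same left index as $w$.
\end{enumerate}

A \emph{good future} is defined by the symmetric conditions (R1)--(R3), with one change in (R2). There we forbid $x^+$ to begin with a word which fits on the right and is obtained from a core by deleting at most two initial excursions. A \emph{cut} is a time with a good past and a good future.

\begin{lemma}\label{splice}
If $0$ is a cut of the diagrams $y$ and $y'$, then $y''=y(-\infty,0)y'[0,\infty)$ lies in $Z$.
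\end{lemma}
\begin{proof}
Call a side \emph{bare} if it is of the first or second kind. A bare side meets time $0$ at a vertex of $Q$. Away from time $0$ we keep the given zones and segments. Near time $0$ there are three cases.

If both sides are bare, with vertices $\hat u$ and $\hat u'$, we join the segments when $u=u'$. Otherwise we insert the basic zone $(u,\emptyset,u')$.

If both sides are stubs, we use their product.

If the left side is bare at $\hat u$ and the right side is a stub $(w,u')$, we apply Lemma \ref{closure}(1). Either we use the zone $(u,w,u')$, or we append the head $a$ to the left segment and use the zone $(u_0,w_0,u')$. The opposite case is symmetric.

Condition (D1) is clear. On the far side of a stub, the vertex and index have not changed, so (D2) persists for the stretch there. Consider a stretch coming from (L1). If it now ends at a zone, time $0$ is a right anchor, at distance $0$ or $|a|$ from the exit word. The inequality in (L1) then gives (D2). If it is joined to a stretch from (R1), the two inequalities give (D2), and they also give validity when neither end is inner. The right side is symmetric.

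For (D3), let $c$ be a core in $\psi(y'')$ which was not inserted. It consists of unabsorbed short excursions of one segment.

Suppose first that time $0$ lies in the closed interval of $c$. Then the sides are (L2) and (R2), and $\psi(y'')=x^-x^+$. If at least three excursions of $c$ precede time $0$, then $c$ does not fit on the left, by (L2). Otherwise it does not fit on the right, by (R2).

Now suppose that $c$ lies strictly to one side, say the left. Then it also occurs in $\psi(y)$, where it is inactive. The excursion before $c$ is the same in both points. For the excursion after $c$ there are three possibilities.
\begin{itemize}
\item It is short in both points, although in either it may have been absorbed and replaced by $\mu_1$.
\item It is the same word in both points.
\item It comes from the stretch in (L1). Then it is valid in both points. By the inequality in (L1), the two versions begin with the same entry word and the same $m_0$ further symbols, or neither begins with an entry word.
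\end{itemize}
In each case $c$ fits in the same way in both points. So it is inactive in $\psi(y'')$.
\end{proof}

Call a time \emph{exposed} if $\psi(y)$ is at $o$ then, and the time lies in the closed interval of no active core. Equivalently, $y$ is at $v$, and the time is not an endpoint of a segment or of an absorbed excursion. Below, ``near'' means within a distance independent of $y$.

\begin{lemma}\label{exposed}
There is a cut near every exposed time.
\end{lemma}
\begin{proof}
Put $x=\psi(y)$. At an exposed time, $x^-$ and $x^+$ are the two halves of $x$, and only the prohibitions in (L2) and (R2) can fail.

Suppose the past is not good. Then an initial part of a core, beginning with $\mu_1\mu_2\mu_3$, ends at our time. This $\mu_1$ does not begin an active core, since our time would lie in its closed interval. So the time between $\mu_1$ and $\mu_2$ is exposed. Its past is good, because a forbidden initial part never ends with $\mu_1$.

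We may therefore assume that our exposed time has a future which is not good. That future begins with a word which ends with $\mu_3d(\delta)\mu_4\mu_5$ and fits on the right. This word is not part of an active core, so the time between $\mu_4$ and $\mu_5$ is exposed. Its future is good, since it begins with $\mu_5$. If its past were not good, it would end with $\mu_1\mu_2\mu_3d(\delta)\mu_4$, fitting on the left. As $d(\delta)$ determines $\delta$, this would be part of an active occurrence of $c(\delta)$, a contradiction.
\end{proof}

\begin{lemma}\label{zonecut}
There is a cut near every zone of a diagram.
\end{lemma}
\begin{proof}
In a product, the time between the two stubs is a cut. So let $z=(u,w,u')$ be plain.

Suppose $u$ is inner. If the preceding stretch is finite, let $t$ be the right anchor given by (D2). If it is infinite, let $t$ be any time at which it is in $Q$, at a distance in $I_\iota$ from $z$. Then $t$ satisfies (L1). If $t$ precedes the left end of $z$, the path from $t$ to $z$ is a head for $z$. Then (R3) holds at $t$, and $t$ is a cut. Otherwise the left end of $z$ has a good past.

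Suppose $u=o$. The left end of $z$ satisfies (L2) unless $x^-$ ends with a forbidden initial part of a core. Such a part cannot overlap an inserted core, since it would then continue beyond $\mu_5$. It has at least three excursions, and $z$ absorbs only the last. So the time between its $\mu_1$ and $\mu_2$ is exposed, and Lemma \ref{exposed} applies.

The right end is treated in the same way. In the outer case, a failure of (R2) makes the time between $\mu_4$ and $\mu_5$ exposed.

We may thus assume that the left end of $z$ has a good past and the right end has a good future. If $z$ is basic, its position is a cut. Otherwise Lemma \ref{closure}(2) gives (R3) at the left end or (L3) at the right end, and that end is a cut.
\end{proof}

\begin{proof}[Proof that $(3)\Rightarrow(1)$ in Theorem \ref{main}]
A sufficiently long interval of a diagram contains a zone, an exposed time, or a very long part of one stretch. In the last case, a visit to $Q$ in the middle of that part satisfies (L1) and (R1). With Lemmas \ref{exposed} and \ref{zonecut}, this shows that cuts occur with bounded gaps. By Lemmas \ref{splicing} and \ref{splice}, $Z=X(\mathcal W)$ for a finite list $\mathcal W$. Then $\pi(Z)=X(\pi\mathcal W)$, and Proposition \ref{conj} finishes the proof.
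\end{proof}

\section{Periodic points and decidability}\label{sec:per}

In this section, lifts and relations refer to $\Gamma$. The passage from periodic points to all points by markers and idempotents follows an idea used by Salo and T\"orm\"a \cite{ST} for sections of block maps.

By Ramsey's theorem we can compute $N$ such that every word of length $N$ contains consecutive nonempty factors $e_1e_2e_3$ with one and the same idempotent relation. Let $P$ be the finite set of points of $X$ with least period at most $N$. Put
\[
d=|V(\Gamma)|,\qquad L=(dN)!,\qquad M_0=2dNL+4N .
\]
For a map $q\colon P\to V(\Gamma)$ with values in one cyclic class, and for $M\geq 2N$, consider the following condition.

\begin{enumerate}
\item[$(P_M)$] Every word $\xi$ of $X$ has a lift with this property: whenever $\xi[a,a+M)=y[a,a+M)$ with $y\in P$, the lift is at $q(\sigma^iy)$ at some time $i\in[a,a+M]$.
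\end{enumerate}

\begin{theorem}\label{decide}
The following are equivalent.
\begin{enumerate}
\item $X$ is conjugate to a renewal system.
\item Some $q$ satisfies $(P_M)$ for some $M$.
\item Some $q$ satisfies $(P_{M_0})$.
\end{enumerate}
Consequently it is decidable, from a presentation, whether an irreducible sofic shift is conjugate to a renewal system.
\end{theorem}
\begin{proof}
The restriction of a selector to $P$ satisfies $(P_M)$ for large $M$. So (1) implies (2).

Assume (2), and let $C$ be the marker set for $N$. We define a selector $\bar q$. At each visit of $x$ to $C$, choose factors $e_1e_2e_3$ in the next $N$ symbols by a fixed rule. Since the relation of $e_2$ is nonempty and idempotent, $e_2^\infty\in P$. At the positions of $e_2$, let $\bar q$ take the value of $q$ at the corresponding shift of $e_2^\infty$. At any other position $i$, let it be $q(\sigma^iy)$ if $x[i-N,i+N]$ agrees with some $y\in P$; such a $y$ is unique. Elsewhere let $\bar q$ be a fixed vertex of the class. This defines a locally constant map.

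Given a finite part of $x$, replace each chosen $e_2$ by a very high power. Relations are unchanged, so we obtain a word of $X$. Take a lift as in $(P_M)$. In each high power, some copy of $e_2$ contains an agreement with $q$. Keep that copy. The words $e_1e_2^a$ and $e_2^be_3$ on its two sides have the same relations as $e_1$ and $e_3$, so we can shorten the lift back to a lift of the original word.

This lift agrees with $\bar q$ within $N$ steps after each visit to $C$. A long interval without visits to $C$ agrees with a point of $P$, and there the lift agrees with $\bar q$ with bounded gaps. By compactness $\bar q$ is a selector, and Theorem \ref{main} gives (1).

Clearly (3) implies (2). Conversely, suppose $q$ satisfies $(P_M)$, and let $\xi$ be a word of $X$. Consider the maximal subwords of length at least $M_0$ which agree with points of $P$. Two of them overlap in fewer than $2N$ symbols. Deleting $2N$ symbols at each end leaves disjoint \emph{interiors}, each of length at least $2dNL$.

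Lifts of an interior are paths in a graph with at most $dN$ nodes, a node being a vertex of $\Gamma$ together with a point of the periodic orbit. Every simple cycle in this graph has length dividing $L$. So we may lengthen each interior by a large multiple of $L$ and still have a word of $X$. Take a lift of that word as in $(P_M)$. In each lengthened interior it agrees with $q$ twice at the same node $\nu$. Hence $\nu$ lies on a closed path of length $L$.

Shorten the parts of the interior before and after one visit to $\nu$, each to length less than $dNL$, preserving endpoints and lengths modulo $L$. Then insert closed paths of length $L$ at $\nu$ to restore the original length. The result is a lift of $\xi$ as required by $(P_{M_0})$.

Finally, $\Gamma$, $N$ and $P$ are computable, and there are finitely many maps $q$. For each, $(P_{M_0})$ is an inclusion between explicitly given regular languages.
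\end{proof}

\begin{question}
The bound $M_0$ is very large. What is the computational complexity of this decision problem?
\end{question}

\section{Flow equivalence and almost finite type shifts}\label{sec:flow}

Conjugacies and symbol expansions are flow equivalences \cite{PS}. An expansion makes room to guess every state in turn.

\begin{theorem}\label{flow}
Every irreducible sofic shift is flow equivalent to a renewal system.
\end{theorem}
\begin{proof}
A single periodic orbit is a renewal system, so let $X$ be infinite. After passing to higher blocks, some symbol $e$ is magic and some periodic point omits $e$. Then $F$ has a cycle $\gamma_0$ which does not use the label $e$. Since all edges labeled $e$ end at one vertex, $F$ also has a cycle $\gamma_1$ which uses that label exactly once.

Replace each symbol $a$ by a word of $n_a$ new symbols, where $n_a$ exceeds the number of edges of $F$. Subdivide the edges of $F$ accordingly. Choose $n_e$ last, so that $\gamma_0$ and $\gamma_1$ acquire coprime lengths. We obtain an aperiodic irreducible presentation of a shift flow equivalent to $X$.

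Number the edges of $F$ labeled $a$. At the $j$th interior position of the word replacing $a$, let $q$ be the $j$th interior vertex of the $j$th of these edges, if there is such an edge. Elsewhere let $q$ be a fixed vertex. Every path agrees with $q$ in each subdivided edge. So $q$ is a selector, and Theorem \ref{main} applies.
\end{proof}

The shift $X$ is of \emph{almost finite type} (AFT) if its Fischer cover is left closing. This means that distinct right asymptotic points of $X_F$ have distinct labels. Consider the condition
\begin{equation}\label{count}
\text{over each periodic orbit $\mathcal O$ of $X$ there are at most $|\mathcal O|$ orbits of $X_F$.}
\end{equation}
It is automatic for orbits with $|\mathcal O|\ge|V(F)|$.

\begin{corollary}\label{aft}
If $F$ is aperiodic and \eqref{count} holds, then $X$ is conjugate to a renewal system. Conversely, an AFT shift conjugate to a renewal system satisfies \eqref{count}.
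\end{corollary}
\begin{proof}
Suppose \eqref{count} holds. For each orbit $\mathcal O\subset P$, choose one point in each orbit over $\mathcal O$, with distinct labels $y\in\mathcal O$. Let $q(y)$ be the vertex of the chosen point at time $0$, and extend $q$ arbitrarily. Since $F$ is right resolving, a lift in $F$ of a long word of $\mathcal O$ enters one of these orbits within $dN$ steps, and traverses it within $dN$ more. So $(P_{2dN})$ holds, and Theorem \ref{decide} applies.

For the converse, a conjugacy of irreducible sofic shifts lifts to a conjugacy of their Fischer covers \cite{Kr}. So we may assume $X=X(\mathcal W)$. Let $V$ be the set of terminal vertices of those words of $\mathcal W^*$ which contain a magic word. Every word of $\mathcal W^*$ can be read from every vertex of $V$. Let $C$ be the set of points of $X_F$ which are in $V$ at time $0$.

A point whose label contains a magic word infinitely often on the left visits $C$ at every boundary of a parsing of that label. Such points are dense, so $C$ is a discrete cross section. Suppose two points of $C$ have the same label. Their pasts can both be continued by one word of $\mathcal W^*$ containing a magic word, after which they merge. By left closing, the pasts are equal, and by right resolving so are the futures. Thus the cover is injective on $C$, which gives \eqref{count}.
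\end{proof}

\begin{example}
Let $X$ be the closure of the set of concatenations of the words $a0^na'$ and $b0^nb'$, $n\ge0$. Its Fischer cover has three vertices. It is aperiodic, and both left and right resolving. Two fixed points lie over $0^\infty$, so $X$ is not conjugate to a renewal system. Now expand $0$ to $00'$. The orbit of $(00')^\infty$ has two points and two preimage orbits, and every other periodic orbit has one. So the expanded shift is conjugate to a renewal system. In particular, conjugacy to a renewal system is not a flow invariant.
\end{example}

\begin{question}
The lists we construct are in general ambiguous. Which sofic shifts are conjugate to $X(\mathcal W)$ for a uniquely decipherable $\mathcal W$?
\end{question}

\appendix
\section{Recoding the cover}\label{app}

\begin{proof}[Proof of Proposition \ref{normal}]
Let $q$ be a selector for $\Gamma$ with constant $K_0$. Normalize $\kappa$ to vanish on the values of $q$. Choose $n$ so that $q(x)$ depends only on $x[-n,n)$, and so that some word $\omega_0$ of length $2n$ contains a magic word and has a lift in $F$ with $\kappa=0$ at its midpoint. Let $H$ have as vertices and edges the words of $X$ of lengths $2n$ and $2n+1$. Regard $X$ as a subshift of $X_H$.

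\smallskip\noindent\emph{Step 1.}
Form a graph with vertices $(g,\omega,c)$, where $g\in V(\Gamma)$, $\omega\in V(H)$, $0\le c<K_0$, and $c=0$ exactly when $g=q(\omega)$. An edge from $(g,\omega,c)$ to $(g',\omega',c')$ is given by an edge $g\to g'$ of $\Gamma$ and an edge $\omega\to\omega'$ of $H$ whose middle symbol is the label of the former. We require $c'=c+1$ unless $c'=0$. This graph maps to $H$, and it presents $X$ because $q$ is a selector. A lift of a point with dense forward orbit eventually stays in one strong component. That component also presents $X$, and we discard the rest.

Identify all vertices over $\omega_0$ to a single vertex $v_1$. Because $\omega_0$ contains a magic word, the graph still presents $X$. For the same reason, $\kappa(g)=0$ at all the identified vertices, so $\kappa$ descends. Let $Q$ consist of $v_1$ and the remaining vertices with $c=0$. Then (G1) holds. In $F$ there are paths of all large lengths divisible by $p$ between the midpoints of two copies of the chosen lift of $\omega_0$. So (G2) holds at $v_1$.

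\smallskip\noindent\emph{Step 2.}
If the first return loops at $v_1$ have only finitely many labels, these labels generate $X$ as a renewal system. Otherwise choose three distinct such labels $a,b,b'$. Replace each vertex $g$ by the pairs $(g,\eta)$, where $\eta$ is the label of a path of length $|a|$ ending at $g$. Replace $H$ by the corresponding higher block graph. The new graph is irreducible. Put $v=(v_1,a)$, and let $v_0$ pair $v_1$ with the suffix of length $|a|$ of $\cdots bbb$. These vertices are distinct and satisfy (G3). A path is at $v$ exactly when it has just completed a first return loop labeled $a$.

Every cycle avoiding $v$ lies in the strong component of $v_0$ in $G-v$. If the cycle passes over $v_1$, we can leave it there and read copies of $b$ to reach $v_0$, and we can enter it there from $v_0$. If it does not, we join it to $v_1$ by shortest paths in both directions, and go round it often enough that the resulting first return loop is longer than $a$.

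Let the new $Q$ consist of $v$ and the vertices of this component which lie over the old $Q$. Then (G1) and (G2) persist. For large $j$, the words $bb'b^j$ and $b'bb^j$ give the two loops required by (G4).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCE} M. Boyle, T. M. Carlsen and S. Eilers, \emph{Flow equivalence and isotopy for subshifts}, Dyn. Syst. 32 (2017).
\bibitem{BC} M. Boyle and S. Chuysurichay, \emph{The mapping class group of a shift of finite type}, J. Mod. Dyn. 13 (2018).
\bibitem{GLS} J. Goldberger, D. Lind and M. Smorodinsky, \emph{The entropies of renewal systems}, Israel J. Math. 75 (1991).
\bibitem{HS} S. Hong and S. Shin, \emph{Cyclic renewal systems}, Theoret. Comput. Sci. 410 (2009).
\bibitem{J} R. Johansen, \emph{Is every irreducible shift of finite type flow equivalent to a renewal system?}, Operator Algebra and Dynamics, Springer Proc. Math. Stat. 58 (2013), 187--209.
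\bibitem{Kr} W. Krieger, \emph{On sofic systems I}, Israel J. Math. 48 (1984).
\bibitem{LM} D. Lind and B. Marcus, \emph{An Introduction to Symbolic Dynamics and Coding}, Cambridge University Press, 1995.
\bibitem{LS} S. Lombardy and J. Sakarovitch, \emph{The universal automaton}, in Logic and Automata, Amsterdam University Press, 2008.
\bibitem{PS} W. Parry and D. Sullivan, \emph{A topological invariant of flows on 1-dimensional spaces}, Topology 14 (1975).
\bibitem{R} A. Restivo, \emph{Finitely generated sofic systems}, Theoret. Comput. Sci. 65 (1989).
\bibitem{ST} V. Salo and I. T\"orm\"a, \emph{Category theory of symbolic dynamics}, Theoret. Comput. Sci. 567 (2015).
\bibitem{W} S. Williams, \emph{Notes on renewal systems}, Proc. Amer. Math. Soc. 110 (1990), 851--853.
\end{thebibliography}

\end{document}
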